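\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Well-posedness of the compressible Navier-Stokes system for velocities in the critical Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study barotropic viscous fluids with pressure $a\rho^\gamma$, $\gamma\ge1$, on the torus of dimension $N=2,3$. We prove local existence, uniqueness and continuous dependence for every initial velocity in $H^{\frac N2-1}$ and every initial density which is bounded and bounded away from zero. Small data give global solutions. These are the spaces of Leray and of Fujita and Kato. Unlike the critical Besov spaces with third index one, they do not control the $L^\infty$ norm of the density: we show that a constant initial density can give a density which is unbounded on every interval $(0,t)$. Uniqueness rests on a new identity, which says that along a trajectory the square of the strain created by the pressure is a time derivative, up to lower order terms. The same identity shows that the flow of a solution of Hoff's type is H\"older continuous of every order less than one, at all times.
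\end{abstract}

\section{Introduction}
On the torus $\T=\R^N/\mathbb Z^N$, with $N=2$ or $3$, we consider the system
\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)-\A u+\n P(\rho)=0,\\
(\rho,\rho u)_{|t=0}=(\rho_0,\rho_0u_0),
\end{cases}
\end{equation}
for the density $\rho$ and the velocity $u$ of a barotropic fluid. The viscosity operator is $\A=\mu\D+(\lambda+\mu)\n\dv$, with constants $\mu>0$ and $\nu=\lambda+2\mu>0$. The pressure is $P(\rho)=a\rho^\gamma$, with $a>0$ and $\gamma\ge1$. Up to a change of $a$ and of the period, the system is invariant under
\begin{equation}\label{scale}
(\rho,u)(t,x)\longrightarrow\big(\rho(\tau t,\sqrt\tau x),\ \sqrt\tau\,u(\tau t,\sqrt\tau x)\big),\qquad\tau>0 .
\end{equation}
The critical Sobolev space for the velocity is therefore $H^{\frac N2-1}$. The incompressible equations are well posed in this space, by the theory going back to Leray \cite{Le} for $N=2$ and by the theorem of Fujita and Kato \cite{FK} for $N=3$. After the work of Zhang \cite{Z}, both results were extended to incompressible fluids with bounded density by Hao, Shao, Wei and Zhang \cite{HSWZ}.

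For (\ref{NS}), local smooth solutions go back to Nash \cite{Na} and global weak solutions to Lions \cite{Li}. Two theories lie between them. The first, started by Danchin \cite{D00,DW}, takes $(\rho_0-1,u_0)$ in the critical space $B^{N/p}_{p,1}\times B^{N/p-1}_{p,1}$. Haspot \cite{Ha} introduced the effective velocity in order to use different Lebesgue indices for the two unknowns, and sought uniqueness with no condition on the gradient of the density. In this scale the problem is now known to be well posed for $p<2N$ \cite{D14,GYZ,GSY} and ill posed for $p\geq 2N$ \cite{CMZ,IO}.

The second theory is that of Hoff \cite{H95,H02}, in which the density is only bounded. Uniqueness was obtained for a linear pressure or under additional regularity of the density in \cite{H06,DFP,DM}. Pescatore and Violini \cite{PV} recently proved it for general pressures when $N=2$ and $u_0\in H^1$. For the system without pressure, Wang, Wu and Xu \cite{WWX} treat bounded densities and velocities in $\dot B^{1/2}_{2,1}$.

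All these uniqueness results require more of the velocity than $H^{\frac N2-1}$. The additional regularity gives $\dv u\in L^1(0,T;L^\infty)$, hence a bounded density, and a velocity which is at worst log-Lipschitz. A control of the density in $L^\infty$ is usually taken as a prerequisite for a critical theory (see the introduction of \cite{Ha}). We show here that the system is well posed in $H^{\frac N2-1}$, although this control fails.

We write $\av f$ for the mean of $f$, $\|f\|_q$ for its $L^q$ norm and $\dot f=\p_tf+u\cdot\n f$. As in \cite{Ha} we set
\begin{equation}\label{vw}
v=\nu^{-1}\n\D^{-1}(P-\av P),\qquad w=u-v,
\end{equation}
so that $\A w=\rho\dot u$ and $\dv u=\dv w+\nu^{-1}(P-\av P)$.

\begin{definition}
We denote by $\E_T$ the set of pairs $(\rho,u)$, with $\rho>0$ a.e., such that:
\begin{itemize}
\item $\rho,\rho^{-1}\in L^\infty(0,T;L^q)$ for all $q<\infty$, and $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$;
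\item $\sqrt t\,\|u(t)\|_\infty$ is bounded and tends to $0$ with $t$;
\item the following scale invariant function belongs to $L^2((0,T),dt/t)$:
$$k(t)=t^{1-\frac N4}\big(\|\n u\|_2+\sqrt t\,\|\dot u\|_2+t\|\n\dot u\|_2\big)+t\|\n w\|_\infty .$$
\end{itemize}
\end{definition}
The conditions on the velocity correspond to those satisfied by the heat flow of an element of $H^{\frac N2-1}$. Solutions are understood in the sense of distributions on $[0,T)\times\T$. Our main result is the following.

\begin{theorem}\label{th1}
Let $\rho_0>0$ be such that $\rho_0,\rho_0^{-1}\in L^\infty(\T)$, and let $u_0\in H^{\frac N2-1}(\T)$.
\begin{enumerate}
\item There is $T>0$ such that (\ref{NS}) has a solution in $\E_T$. It satisfies $\|\rho(t)\|_\infty\le Ct^{-1/\gamma}$ and
\begin{equation}\label{cont}
(\rho,u)\in C\big([0,T];L^q\times H^{\frac N2-1}\big)\quad\mbox{for all }q<\infty .
\end{equation}
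\item For every $T>0$ there is at most one solution in $\E_T$.
\item If $(\rho_0^n,u_0^n)\to(\rho_0,u_0)$ in $L^1\times H^{\frac N2-1}$, with $\rho_0^n$ and $1/\rho_0^n$ uniformly bounded, then the solutions exist on a common interval $[0,T]$ and converge in the spaces (\ref{cont}).
\end{enumerate}
\end{theorem}

\begin{remark}
For $N=2$ the only assumption on the velocity is that the kinetic energy is finite. The existence and uniqueness statement appears to be new even for $\rho_0=1$ and $\gamma=1$. Uniqueness is asserted in $\E_T$; we make no claim about arbitrary finite energy weak solutions.
\end{remark}

\begin{theorem}\label{th2}
For every $M_0\geq1$ there is $\e_0>0$ such that, if
$$M_0^{-1}\le\rho_0\le M_0\quad\mbox{and}\quad\|\rho_0-\av{\rho_0}\|_2+\|u_0\|_{H^{\frac N2-1}}\le\e_0,$$
then the solution is global and belongs to $\E_T$ for all $T$.
\end{theorem}

The next statement shows that these results lie outside any theory with bounded density.

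\begin{theorem}\label{th3}
Let $\rho_0=1$ and $u_0=\n\phi$, where $\phi(x)=|\log|x||^{2/5}$ near $0$ and $\phi$ is smooth elsewhere. Then $u_0\in H^{\frac N2-1}$, and the density given by theorem \ref{th1} is unbounded on $(0,t)\times\T$ for every $t>0$.
\end{theorem}

The difficulty in theorem \ref{th1} is uniqueness. Since $P\le C/t$, the gradient of $v$ at a small scale $r$ is bounded by $Ct^{-1}|\log r|$, and this is useless for an Osgood argument starting from $t=0$. We shall see that such a strain cannot last, because it deforms the pressure field which creates it. On average along each trajectory, $|\log r|$ can be replaced by $|\log r|^{1/2}$ (proposition \ref{strain}). This gives new information for bounded densities as well.

\begin{theorem}\label{th4}
Let $P$ be any $C^1$ function on $[0,\infty)$. Let $\rho\ge0$ be a bounded solution of the mass equation on $[0,T]\times\T$, with $u\in L^2(0,T;H^1)$ and $\n w\in L^1(0,T;L^\infty)$. Then there is $C$ such that the flow $X_t$ of $u$ satisfies
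$$\Big|\log\frac{|X_t(x)-X_t(y)|}{|x-y|}\Big|\le C\Big(\log\frac e{|x-y|}\Big)^{\frac12}\qquad(x\ne y,\ 0\le t\le T).$$
In particular $X_t$ and $X_t^{-1}$ belong to $C^\alpha$ for all $\alpha<1$, and they preserve Hausdorff dimension.
\end{theorem}

\begin{remark}
For such solutions the log-Lipschitz bound used in \cite{HS,DM} gives a H\"older exponent which decays with time. For the Euler equations with bounded vorticity this decay does occur \cite{BC}; theorem \ref{th4} depends on the fact that $v$ is a gradient. The idea that a logarithmic strain may weaken its own source was suggested to us by the study of corners of vortex patches in \cite{EJ}.
\end{remark}

Section \ref{s2} collects notation and tools. Sections \ref{s3} and \ref{s4} contain the estimates for the momentum and mass equations, and the proof of theorem \ref{th4}. Theorem \ref{th1} is proved in section \ref{s5}, and theorems \ref{th2} and \ref{th3} in section \ref{s6}. A commutator estimate and a weighted inequality are left to the appendix.

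\section{Changes of scale and basic tools}\label{s2}
We write $f\lesssim g$ for $f\le Cg$. The distance on a torus is denoted by $|x-y|$, and functions on a torus are also seen as periodic functions on $\R^N$.

\subsection{Changes of scale}
To work \emph{in the frame $\tau$} means to apply (\ref{scale}) and keep the same letters. The torus becomes $\T_R=\R^N/R\mathbb Z^N$ with $R=\tau^{-1/2}$, the pressure becomes $P=\tau a\rho^\gamma$, and $k(t)$ becomes $k(\tau t)$. We always have $\tau\le T$, so $R$ is bounded from below. The constants in the nonhomogeneous Sobolev embeddings, in the Calder\'on-Zygmund estimates and in the maximal theorem are then independent of $\tau$. We recall from \cite{St} that $\n^2\D^{-1}$ has norm $O(q)$ on $L^q$ for $q\ge2$, and maps $L^\infty$ to $BMO$.

The operator $B=(1-\A)^{-1}$ has a smooth symbol of order $-2$, and $B\n=\n(1-\nu\D)^{-1}$. By Sobolev embedding,
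\begin{equation}\label{B}
B:L^s\longrightarrow H^1\cap W^{1,5}\hookrightarrow L^2\cap L^\infty\qquad\mbox{for }\tfrac{15}8\le s\le2 .
\end{equation}
Let $\M$ be the maximal operator, and $\M_s$ its restriction to radii at most $s$. For continuous $f\in W^{1,1}_{loc}$ we have (see \cite{CDL})
\begin{equation}\label{max}
|f(x)-f(y)|\lesssim|x-y|\big(\M_{2|x-y|}\n f(x)+\M_{2|x-y|}\n f(y)\big).
\end{equation}

\subsection{A substitute for pointwise bounds on the density}
Suppose that, for some $M\ge1$ and some large $q$,
\begin{equation}\label{dens}
\|(\rho-M)_+\|_q+\|(\rho^{-1}-M)_+\|_q\le C .
\end{equation}
Then $\rho^\alpha$ is bounded where $\frac1{2M}\le\rho\le2M$, and its restriction to the complement of this set is bounded in $L^s$ whenever $s|\alpha|\le q$. Given $\alpha\in\R$ and $1\le s_0<s<s_1\le\infty$, H\"older's inequality thus yields, if $q$ is large enough,
\begin{equation}\label{mult}
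\|\rho^\alpha f\|_s\lesssim\|f\|_{L^s\cap L^{s_1}},\qquad\|\rho^\alpha f\|_{L^s+L^{s_0}}\lesssim\|f\|_s .
\end{equation}
For $\alpha>0$ only the first term of (\ref{dens}) is needed. Writing $f=B(\rho^{-1/2}\sqrt\rho f)-B\A f$, we also get
\begin{equation}\label{coer}
\|f\|_2\lesssim\|\sqrt\rho f\|_2+\|\n f\|_2 .
\end{equation}

\subsection{Trajectories}\label{traj}
Let $(\rho,u)\in\E_T$ be a solution. By \cite{DL}, $\rho$ is a renormalized solution of the mass equation, and $\rho^{\pm1}\in C([0,T];L^q)$ for $q<\infty$. The superposition principle \cite[theorem 8.2.1]{AGS} provides a finite measure space $(\Omega,\pi)$ and integral curves $t\mapsto X(t,\omega)\in\R^N$ of $u$ such that
\begin{equation}\label{push}
\int_\Omega\varphi(X(t))\,d\pi=\int\varphi\,\rho(t)\,dx\qquad\mbox{for periodic }\varphi\mbox{ and }0\le t\le T.
\end{equation}
We do not assume that these curves are determined by their starting points. If $f\in C([s,t];L^3)$ and $\dot f\in L^1(s,t;L^{6/5})$, then
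\begin{equation}\label{chain}
f(t,X(t))-f(s,X(s))=\int_s^t\dot f(\sigma,X(\sigma))\,d\sigma\qquad\pi\mbox{-a.e.}
\end{equation}
Indeed, mollifying $f$ in $x$ produces an error which tends to $0$ in $L^1(L^{6/5})$ by the commutator lemma of \cite{DL}, and $\rho\in L^\infty(L^6)$. In the frame $\tau$ we replace $X$ by $\tau^{-1/2}X(\tau\,\cdot)$ and $\pi$ by $\tau^{-N/2}\pi$, so that (\ref{push}) is preserved. Norms of functions on $\Omega$ are taken with respect to $\pi$.

\section{Estimates for the momentum equation}\label{s3}
In this section the solutions are smooth, and $q_0=15+4\gamma$. We begin with a version of Hoff's estimates \cite{H95} on a unit time interval.

\begin{proposition}\label{hoff}
In a frame $\tau\le1$, assume that on $[\frac14,1]$ inequality (\ref{coer}) holds with constant $C_0$, and that
$$\|(\rho-M)_+\|_{q_0}\le1,\qquad\av P\le C_0,\qquad\|P-\av P\|_{L^2\cap L^4}\le b.$$
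If $\epsilon^2=b^2+\int_{1/4}^1\|\n u\|_2^2\,dt$ is small enough, then
$$\sup_{[\frac12,1]}\big(\|\n u\|^2_{L^2\cap L^4}+\|\sqrt\rho\,\dot u\|_2^2\big)+\int_{1/2}^1\big(\|\dot u\|_{H^1}^2+\|\n w\|_{W^{1,4}}^2\big)dt\le C\epsilon^2 .$$
The threshold and $C$ depend only on $M,C_0,\gamma,\mu,\nu$.
\end{proposition}
\pf Let $y=\|\sqrt\rho\,\dot u\|_2$. From $\n w=B\n w-\n B(\rho\dot u)$, (\ref{B}), (\ref{mult}) and (\ref{coer}) we get
\begin{equation}\label{ell}
\|\n u\|_4+\|\n w\|_4\lesssim\|\n u\|_2+y+b,\qquad\|\n^2w\|_4\lesssim\|\dot u\|_{H^1}\lesssim y+\|\n\dot u\|_2 .
\end{equation}
For a suitable constant $C'$, the quantity
$$I=\frac12\int\big(\mu|\n u|^2+(\lambda+\mu)(\dv u)^2\big)-\int(P-\av P)\dv u+C'b^2$$
is comparable to $\|\n u\|_2^2+b^2$. Multiply the momentum equation by $\dot u$, first as it stands and then after applying $\p_t+\dv(u\,\cdot)$. Since $\dot P=-\gamma P\dv u$, this gives Hoff's two inequalities
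$$I'+y^2\lesssim\int\big(|\n u|^3+P|\n u|^2\big),\qquad(y^2)'+c\|\n\dot u\|_2^2\lesssim\int\big(|\n u|^4+P^2|\n u|^2\big).$$
By (\ref{ell}), the first right-hand side is at most $C\sqrt I\,(I+y^2)+CI$. There is $t_1\in[\frac14,\frac38]$ with $I(t_1)\lesssim\epsilon^2$, so a continuity argument gives $\sup_{[t_1,1]}I+\int_{t_1}^1y^2\lesssim\epsilon^2$. On $[t_1,1]$ the second right-hand side is then at most $C(y^4+\epsilon^2)$. We choose $t_2\in[\frac38,\frac12]$ with $y(t_2)\lesssim\epsilon$, apply Gr\"onwall's lemma on $[t_2,1]$, and use (\ref{ell}) again.\fin

Let $U_\tau$ be the truncation of the Fourier series of $u_0$ to $|n|\le\tau^{-1/2}$, and set
$$\mathcal K(\tau)^2=\tau^{1-\frac N2}\sum_n\min(1,\tau|n|^2)|\hat u_0(n)|^2+\sqrt\tau,$$
$$\Phi(T)=\sup_{\tau\le T}\Big(\mathcal K(\tau)+\sqrt\tau\sum_{|n|\le\tau^{-1/2}}|\hat u_0(n)|\Big)+\mathbf 1_{N=3}\Big(\int_0^T\mathcal K^2\,\frac{d\tau}\tau\Big)^{\frac12}.$$
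For $T\le1$, the Cauchy-Schwarz inequality and Fubini's theorem give
\begin{equation}\label{Phi}
\Phi(T)\lesssim\|u_0\|_{H^{\frac N2-1}}+T^{1/4}.
\end{equation}
By density of trigonometric polynomials, $\Phi(T)\to0$ as $T\to0$, uniformly for $u_0$ in a compact subset of $H^{\frac N2-1}$.

\begin{proposition}\label{crit}
Let $T\le1$ and $\rho_0\le M$. Assume that on $(0,T]$
\begin{equation}\label{H}
\sqrt t\,\|u(t)\|_\infty\le1,\qquad\|(\rho(t)-M)_+\|_{q_0}+\|(\rho^{-1}(t)-M)_+\|_{q_0}\le t^{\frac N{2q_0}} .
\end{equation}
If $\Phi(T)$ is small enough, depending on $M$, then for $t\le T$
\begin{equation}\label{unif}
\|k\|_{L^2((0,t),\frac{ds}s)}+\sqrt t\,\|u(t)\|_\infty+t^{1-\frac N4}\|\n u(t)\|_2+\|u(t)-U_t\|_{H^{\frac N2-1}}\le C\Phi(t).
\end{equation}
\end{proposition}
\pf We work in the frame $\tau\le T$, on $[0,1]$. There (\ref{dens}) holds with $q=q_0$, and $\av P+\|P\|_{L^2\cap L^4}\lesssim\tau^{1/4}$. Let $U$ be the rescaled $U_\tau$. Its spectrum lies in a fixed ball, and
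$$\|u_0-U\|_2+\|\n U\|_{L^2\cap L^4}\lesssim\mathcal K(\tau),\qquad\|U\|_\infty\le\Phi(\tau).$$
The field $z=u-U$ solves $\rho\dot z-\A z=\A U-\n P-\rho u\cdot\n U$. Hence, by (\ref{mult}),
$$\frac d{dt}\|\sqrt\rho z\|_2^2+c\|\n z\|_2^2\lesssim\mathcal K(\tau)^2+t^{-1/2}\mathcal K(\tau)\|\sqrt\rho z\|_2,$$
so that $\sup_{[0,1]}\|\sqrt\rho z\|_2^2+\int_0^1\|\n u\|_2^2\lesssim\mathcal K(\tau)^2$. Proposition \ref{hoff} applies. With (\ref{coer}), it gives $\|z(1)\|_{H^1\cap W^{1,4}}\lesssim\mathcal K(\tau)$, which bounds the last three terms of (\ref{unif}) at $t=\tau$.

In the original variables we have shown that $\tau^{1-\frac N2}\int_0^\tau\|\n u\|_2^2\lesssim\mathcal K(\tau)^2$. Taking $\tau=t$ if $N=2$, and summing over $\tau=2^{-j}t$ if $N=3$, we get
$$\int_0^ts^{1-\frac N2}\|\n u\|_2^2\,ds\lesssim\Phi(t)^2 .$$
The numbers $\epsilon^2$ of proposition \ref{hoff} in the frames $2^{-j}t$ therefore have sum $O(\Phi(t)^2)$. As $W^{1,4}\hookrightarrow L^\infty$, this bounds the first term.\fin

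\section{The mass conservation equation}\label{s4}
\subsection{Integrability of the density}
\begin{proposition}\label{mass}
Let $(\rho,u)\in\E_T$ be a solution, with $M^{-1}\le\rho_0\le M$ and $\av P\le aM^\gamma$ on $[0,T]$. Set $\e(t)=\|k\|_{L^2((0,t),ds/s)}$. Then, for an absolute constant $C$ and all $q\ge2$,
\begin{equation}\label{Lq}
\|(\rho^{\pm1}(t)-M)_+\|_q\le CM\e(t)\sqrt q\;e^{C\e(t)^2q}\,t^{\frac N{2q}} .
\end{equation}
Moreover, with a constant depending only on the coefficients and on bounds for $M$, $T$ and $\e(T)$,
\begin{equation}\label{Linf}
\|\rho(t)\|_\infty^\gamma\le C/t .
\end{equation}
\end{proposition}
\pf Let $f=(\rho^{\pm1}-M)_+$ and $z=\|f\|_q$. Renormalization gives
$$\frac d{dt}z^q=\mp\int\big((q\mp1)f^q+qMf^{q-1}\big)\dv u .$$
Since $z(0)=0$ and $\n u\in L^2(L^2)$, we have $z(s)^q\le C_q\sqrt s$. By Jensen's inequality $\av P\ge aM^{-\gamma}$. For both signs it follows that $\mp\dv u\le|\dv w|$ on $\{f>0\}$. On this set the positive part of $\mp\dv u$ is thus $O(k/t)$ in $L^\infty$ and $O(kt^{\frac N4-1})$ in $L^2$. By interpolation,
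$$z'\le C\frac kt\big(z+Mt^{\frac N{2q}}\big).$$
We apply Gr\"onwall's lemma on $[s,t]$ and use $\int_s^tk\,d\sigma/\sigma\le\e(t)\sqrt{\log(t/s)}$. The contribution of $z(s)$ vanishes as $s\to0$, and there remains
$$z(t)\le CM\int_0^te^{C\e(t)\sqrt{\log(t/\sigma)}}\,k(\sigma)\sigma^{\frac N{2q}}\frac{d\sigma}\sigma .$$
The exponential is at most $e^{C\e(t)^2q}(t/\sigma)^{\frac N{4q}}$, so (\ref{Lq}) follows from the Cauchy-Schwarz inequality.

Next, $\frac d{dt}\int\rho^q=-(q-1)\int\rho^q\dv u$. By Jensen's inequality, $y=\|\rho\|_q$ satisfies
$$y'\le C(1+k/t)\,y-\frac a{2\nu}\,y^{1+\gamma},$$
uniformly in $q\ge2$. We integrate the resulting linear inequality for $y^{-\gamma}$ on $[t/2,t]$ and let $q\to\infty$ to get (\ref{Linf}).\fin

Since $\e(\tau)\to0$, inequality (\ref{Lq}) implies that for each fixed $K$
\begin{equation}\label{MT}
\sup_{t\le\tau}\|\rho(t)\|_{K|\log\tau|}\le\tau^{-o(1)}\qquad\mbox{as }\tau\to0 .
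\end{equation}

\subsection{The strain along a trajectory}
We set $f_{[s]}=e^{s^2\D}f=g_s*f$. Let $0\le P\le P_*$ on $\T_R$, and let $v$ be given by (\ref{vw}). We have $\p_sv_{[s]}=2\nu^{-1}s\n P_{[s]}$. Integrating in $s$, we get, with constants depending only on $P_*$ and $\nu$,
\begin{equation}\label{zyg}
\|v-v_{[s]}\|_\infty\lesssim s,\qquad\|\p_s\n v_{[s]}\|_\infty+\|\n^2v_{[s]}\|_\infty\lesssim\frac1s .
\end{equation}
Also $\|\n v_{[R]}\|_\infty\lesssim1$, as one sees on the Fourier series. Hence $\|\n v_{[s]}\|_\infty\lesssim\log(eR/s)$ for $s\le R$. The following proposition is the key point of the paper.

\begin{proposition}\label{strain}
On a time interval, let $0\le P\le P_*$ and $u=v+w$, with $v$ given by (\ref{vw}). Assume that
$$\|\n w\|_\infty+\|\p_tP+\dv(Pu)\|_\infty\le\kappa(t),\qquad\kappa\in L^1 .$$
Let $x_0(t)$ be an integral curve of $u$. For $0<s\le R$ set
$$S(t,s)=\n v_{[s]}(t,x_0(t)),\qquad H(t,s)=\int_s^RP_{[\sigma]}(t,x_0(t))\,\frac{d\sigma}\sigma .$$
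Then $0\le H\le P_*\log(R/s)$, $0\le-s\p_sH\le P_*$, and
\begin{equation}\label{key}
\Big|\p_tH(t,s)-\frac\nu2|S(t,s)|^2\Big|\le C(1+\kappa(t))\log\frac{eR}s,
\end{equation}
where $C$ depends only on $P_*$ and $\nu$.
\end{proposition}
\pf Only (\ref{key}) needs a proof. By (\ref{zyg}), for all $z\in\R^N$,
\begin{equation}\label{taylor}
|u(x_0+z)-u(x_0)-S(t,s)z|\lesssim(1+\kappa)\big(s+|z|^2/s\big).
\end{equation}
Testing the equation for $P$ against $g_s(\cdot-x_0(t))$, we find
\begin{align*}
\frac d{dt}P_{[s]}(t,x_0(t))&=\int_{\R^N}P(x_0+z)\big(u(x_0+z)-u(x_0)\big)\cdot\n g_s(z)\,dz+O(\kappa)\\
&=\int_{\R^N}P(x_0+z)\,Sz\cdot\n g_s(z)\,dz+O(1+\kappa).
\end{align*}
The Gaussian satisfies $z_j\p_ig_s=-2s^2\p_{ij}g_s-\delta_{ij}g_s$. The last integral is therefore equal to
$$-2s^2\,S:\n^2P_{[s]}(x_0)-P_{[s]}(x_0)\operatorname{tr}S .$$
Now $\operatorname{tr}S=\nu^{-1}(P_{[s]}(x_0)-\av P)$ is bounded, and $2s\n^2P_{[s]}(x_0)=\nu\p_sS$. Thus
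$$\frac d{dt}P_{[s]}(t,x_0(t))=-\frac\nu2\,s\,\p_s|S|^2+O(1+\kappa).$$
We integrate with respect to $ds/s$ and use $|S(t,R)|\lesssim1$.\fin

\subsection{Proof of theorem \ref{th4}}
Adding a constant to the pressure, we may assume that $P\ge0$. As $\dv u\in L^1(L^\infty)$, the renormalized mass equation shows that proposition \ref{strain} applies, with $R=1$. The field $u$ is log-Lipschitz, so it has a flow of homeomorphisms. Let $x_0(t)=X_t(x)$, $s(t)=|X_t(x)-X_t(y)|$ and $L=\max_{[0,T]}\log(e/s)$, and write $S$ for $S(t,s(t))$. By (\ref{taylor}), $|(\log s)'|\le|S|+C(1+\kappa)$. Hence (\ref{key}) gives
$$\frac d{dt}H(t,s(t))\ge\frac\nu4|S|^2-C(1+\kappa)L .$$
Since $0\le H\le P_*L$, we get $\int_0^T|S|^2\lesssim L$. The total variation of $\log s$ is therefore $O(\sqrt L)$. In particular $L\lesssim\log(e/s(0))$, and the theorem follows.\fin

\section{The proof of theorem \ref{th1}}\label{s5}
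\subsection{Strategy of the proof}
Existence follows from a bootstrap between propositions \ref{crit} and \ref{mass}. For uniqueness, write the distance between two solutions at time $t$ as $\exp(-\Lambda(t)^2)$. We first deduce from (\ref{MT}) that $\Lambda(t)/|\log t|\to\infty$ as $t\to0$. We then deduce from proposition \ref{strain} that $\Lambda$ decreases by at most a constant when $t$ is multiplied by a fixed factor. Only $O(|\log t|)$ such steps are needed to go from $t$ to $T$, so $\Lambda$ must be infinite.

\subsection{Proof of the existence}
\subsubsection*{Approximate solutions and uniform bounds}
Let $(\rho^n,u^n)$ be the smooth solution with data $(e^{\D/n}\rho_0,e^{\D/n}u_0)$, and let $T^n$ be its lifespan. We use the classical local theory (see \cite{Na,DW} and \cite[chapter 10]{BCD}). By the usual $H^s$ energy estimates, a smooth solution can be continued as long as
\begin{equation}\label{blow}
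\rho\in L^\infty(W^{1,4}),\qquad\rho^{-1}\in L^\infty(L^\infty),\qquad u\in L^\infty(H^2)\cap L^2(W^{2,4}).
\end{equation}
Conservation of mass and the energy inequality allow us to fix $M$, independent of $n$, such that $2/M\le\rho_0\le M/2$ and $\av{P(\rho^n)}\le aM^\gamma$ at all times. Smoothing the data does not increase $\Phi$.

The inequalities (\ref{H}) hold strictly for small positive times. As long as they hold, proposition \ref{crit} gives (\ref{unif}), and (\ref{Lq}) holds with $\e(t)\le C\Phi(t)$. If $T\le1$ is chosen with $\Phi(T)$ small enough, these two estimates improve (\ref{H}) by a factor $2$. Hence (\ref{unif}), (\ref{Lq}) and (\ref{Linf}) hold for $t<\min(T,T^n)$, uniformly in $n$.

Suppose that $T^n\le T$, and drop the index $n$. On $[T^n/2,T^n)$ the density is bounded, $\n w\in L^2(W^{1,4})$ and $\sqrt\rho\,\dot u\in L^\infty(L^2)$. So $\dv u\in L^1(L^\infty)$, and $\rho^{-1}$ is bounded. Furthermore
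$$\frac d{dt}\|\n\rho\|_4\lesssim(1+\|\n u\|_\infty)\|\n\rho\|_4+\|\n^2w\|_4,\qquad\|\n v\|_\infty\lesssim\log(e+\|\n\rho\|_4).$$
Thus $\n\rho\in L^\infty(L^4)$, and (\ref{blow}) follows from $\A u=\rho\dot u+\n P$. This contradiction shows that $T^n>T$.

\subsubsection*{Compactness arguments}
The sequence $u^n$ is bounded in $L^\infty(L^2)\cap L^2(H^1)$. Away from $t=0$ it is bounded in $L^\infty(H^1)$, and $\p_tu^n$ is bounded in $L^2(L^2)$. Up to extraction, $u^n\to u$ in $C_{loc}((0,T];H^{\frac N2-1})$ and in $L^2(0,T;L^4)$. Also $\rho^n(t)\rightharpoonup\rho(t)$ in every $L^q$, uniformly in $t$. The pair $(\rho,u)$ solves the mass equation, and does so in the renormalized sense.

Away from $t=0$, $\dv w^n$ is bounded in $L^2(H^1)$, and the equation for $P(\rho^n)$ shows that its time derivative is bounded in $L^2(H^{-1})$. Being also bounded in $L^2(0,T;L^2)$, it converges strongly in $L^1(0,T;L^2)$. We now argue as in \cite{Li}. With bars denoting weak limits,
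$$\int\big(\overline{\rho\log\rho}-\rho\log\rho\big)(t)=-\int_0^t\!\!\int\big(\overline{\rho\dv u}-\rho\dv u\big)=-\frac1\nu\int_0^t\!\!\int\big(\overline{\rho P}-\rho\overline P\big)\le0,$$
because $P$ is increasing. The functions $t\mapsto\int\rho^n\log\rho^n$ are equicontinuous. By strict convexity, $\rho^n\to\rho$ in $C([0,T];L^q)$ for all $q<\infty$.

The limit therefore solves (\ref{NS}). It inherits (\ref{unif}), (\ref{Lq}) and (\ref{Linf}), so it belongs to $\E_T$. The last term of (\ref{unif}) gives the continuity of $u$ at $t=0$, and shows that $u^n\to u$ in $C([0,T];H^{\frac N2-1})$. This proves part 1.

For a sequence of data as in part 3, the constants $M$ and $T$ and the decay of $\Phi$ are uniform. The same compactness argument applies to the corresponding solutions, so part 3 is a consequence of part 2.

\subsection{The proof of the uniqueness}
Let $(\rho_i,u_i)\in\E_T$, $i=1,2$, be two solutions with the same data, and write $\delta f=f_1-f_2$. From now on the constants may depend on $T$ and on the two solutions, but not on the frame. By gluing the two measures of section \ref{traj} along their common initial marginal \cite[lemma 5.3.2]{AGS}, we may define the trajectories $X_1,X_2$ on the same space $(\Omega,\pi)$, with $X_1(0)=X_2(0)$. We set
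$$\xi=X_1-X_2,\qquad\ell=\log\frac{\rho_1(X_1)}{\rho_2(X_2)},\qquad m=\rho_1\delta u,\qquad d=\|\sqrt{\rho_1}\,\delta u\|_2 .$$
On functions of $(t,\omega)$ a dot denotes the time derivative.

\subsubsection*{First step: the equations for the differences}
We work in a frame $\tau\le T$, at times $t\le1$. By proposition \ref{mass}, both densities satisfy (\ref{dens}) for every $q<\infty$, and we use (\ref{mult}) freely. For fixed $\alpha\geq0$ and $2\le q<\infty$ we have
\begin{equation}\label{small}
\|\tau\rho_i^\alpha\|_q+\|\tau\rho_i(X_i)^\alpha\|_q\lesssim\tau^{1-\frac N{2q}}\lesssim\tau^{1/4},\qquad\|\xi\|_\infty\lesssim1 .
\end{equation}
Let
$$\kappa(t)=\tau^{1/4}+\sum_i\big(\|u_i\|_\infty+\|\n w_i\|_\infty+\|\n u_i\|_{L^2\cap L^{50}}+\|\dot u_i\|_{H^1}\big).$$
For $\theta\le t\le1$, the definition of $\E_T$ and (\ref{small}) give
\begin{equation}\label{kap}
\kappa(t)\le C_\theta\big(k_1(\tau t)+k_2(\tau t)+o(1)\big),
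\end{equation}
where $o(1)$ is bounded and tends to $0$ with $\tau$. So there is $C_0$, independent of $\theta$, such that
\begin{equation}\label{C0}
\sup_{[\theta,1]}\|u_1\|_\infty+\|\kappa\|_{L^2(\theta,1)}\le C_0
\end{equation}
in each of two cases: $\theta=\frac12$ and $\tau\le T$; or $\theta$ arbitrary and $\tau$ small, depending on $\theta$. In the rest of this step $t\in[\theta,1]$ and (\ref{C0}) holds. The constants do not depend on $\theta$.

We separate the effects of displacement and of compression on the pressure. A splitting of this kind is used in \cite{PV}, and the duality argument below comes from \cite{Lo,CDL}. Let $p_i=\tau a\rho_i(X_i)^{\gamma-1}$ and $p=\min(p_1,p_2)$. We define $\Pi$, $\Pi'$ and $V$ by
\begin{equation}\label{Pi}
\int\Pi\varphi\,dx=\int_\Omega p\,\big(\varphi(X_1)-\varphi(X_2)\big)d\pi,\qquad\Pi'=\delta P-\Pi,\qquad V=-B\n\Pi .
\end{equation}

\begin{lemma}\label{press}
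We have
$$\|\n\D^{-1}\delta\rho\|_{L^{30}+L^{40}}+\|\n\D^{-1}\Pi\|_{L^2\cap L^5}\lesssim\|\xi\|_{40},\qquad\|\Pi'\|_{L^2\cap L^{7/2}}\lesssim\|\ell\|_4,$$
$$\|V\|_{40}\lesssim\sum_i\big\|\tau\rho_i(X_i)^{\gamma-\frac1{40}}\xi\big\|_{40}.$$
\end{lemma}
\pf By (\ref{max}), (\ref{push}) and (\ref{mult}),
$$\Big|\int\delta\rho\,\varphi\Big|\lesssim\|\xi\|_{40}\sum_i\|(\M\n\varphi)(X_i)\|_{40/39}\lesssim\|\xi\|_{40}\|\n\varphi\|_{L^{40/39}\cap L^{30/29}} .$$
This bounds $\n\D^{-1}\delta\rho$ by duality. For $1<s<\infty$, the function $(\rho_i^{-1/s'}f)(X_i)$ has the same $L^{s'}$ norm as $f$. So (\ref{max}) and duality give
$$\|V\|_s\lesssim\|\n\D^{-1}\Pi\|_s\lesssim\sum_i\big\|\tau\rho_i(X_i)^{\gamma-\frac1s}\xi\big\|_s .$$
Next, $\int\Pi'\varphi=\int_\Omega\big((p_1-p)\varphi(X_1)-(p_2-p)\varphi(X_2)\big)d\pi$ and $0\le p_i-p\le(\gamma-1)p_i|\ell|$. Hence $\|\Pi'\|_s\lesssim\sum_i\|\tau\rho_i(X_i)^{\gamma-1/s}\ell\|_s$. We conclude by H\"older's inequality and (\ref{small}).\fin

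As in \cite{DM}, we measure the momentum in a negative norm. We use
$$\|m\|_*=\inf\big\{\|f\|_{L^2\cap L^5}+\|g\|_{L^{15/8}+L^{40/21}}\ :\ m=\dv f+g\big\},$$
for which $\|Bm\|_{H^1\cap W^{1,5}}+\|Bm\|_*\lesssim\|m\|_*$. The difference of the momentum equations reads
\begin{equation}\label{m}
\p_tm+\p_j(u_1^jm)-\A\delta u+\n\delta P=F,\qquad F=-\delta\rho\,\dot u_2-m\cdot\n u_2 .
\end{equation}
With $b=\n\D^{-1}\delta\rho$ we have $\delta\rho\,\dot u_2=\p_j(b^j\dot u_2)-b\cdot\n\dot u_2$. Moreover $\|m\cdot\n u_2\|_{15/8}\le d\,\|\sqrt{\rho_1}\n u_2\|_{30}$. Since $H^1\hookrightarrow L^2\cap L^6$, lemma \ref{press} gives
\begin{equation}\label{F}
\|F\|_*\lesssim\kappa\,(\|\xi\|_{40}+d).
\end{equation}

In the spirit of \cite{Li,De}, we correct $\xi$ and $\ell$ by a potential of the momentum:
$$\psi=Bm,\qquad\zeta=\xi+\psi(X_1),\qquad\eta=\ell-(\dv\psi)(X_1).$$
We set
$$E=\int m\cdot\psi\approx\|\psi\|_{H^1}^2,\qquad y=\|\zeta\|_{40}+\|\eta\|_4,\qquad h=(1+\kappa)(y+d).$$
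By (\ref{mult}) and (\ref{B}),
\begin{equation}\label{psi}
\|m\|_{L^2+L^{40/21}}+\|\delta u\|_{L^2+L^{40/21}}+\|\psi\|_{H^1\cap W^{1,5}}\lesssim d .
\end{equation}
By interpolation, for every $\epsilon>0$,
\begin{equation}\label{interp}
\|\xi-\zeta\|_{40}+\|\ell-\eta\|_4+\|\sqrt{\rho_1}\n\psi\|_2\lesssim\|\psi\|_{H^1\cap W^{1,9/2}}\le\epsilon d+C_\epsilon\sqrt E .
\end{equation}
Finally, for $A\ge1$, let $J=E+y^2/A$ and
$$\Gamma=\sum_i\Big((\M\n v_2)(X_i)+\tau\|\rho_1\|_\infty^{\frac1{40}}\rho_i(X_i)^{\gamma-\frac1{40}}\Big),\qquad\epsilon_A=\sup_{[\theta,1]}\|\Gamma\mathbf 1_{\Gamma>A}\|_{40}.$$

\begin{lemma}\label{diff}
We have $\|\p_t\psi\|_*\lesssim h$, and
\begin{equation}\label{zeta}
\dot\zeta=u_2(X_1)-u_2(X_2)+V(X_1)+Z(X_1)\qquad\mbox{with}\quad\|Z\|_{L^2\cap L^\infty}\lesssim h,
\end{equation}
\begin{equation}\label{J}
J'+\tfrac12d^2\le CA(1+\kappa^2)J+\epsilon_A^2\|\xi\|_\infty^2,
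\end{equation}
where $C$ is independent of $A$.
\end{lemma}
\pf Applying $B$ to (\ref{m}) gives
\begin{equation}\label{psit}
\p_t\psi=\A B\delta u-\p_jB(u_1^jm)-\n(1-\nu\D)^{-1}\delta P+BF .
\end{equation}
By lemma \ref{press}, $\|(1-\nu\D)^{-1}\delta P\|_{H^1\cap W^{1,5}}\lesssim\|\xi\|_{40}+\|\ell\|_4\lesssim y+d$. With (\ref{F}) and (\ref{psi}), this proves the first assertion.

Let $D_t=\p_t+u_1\cdot\n$ and $G_i=\dv u_i-P_i/\nu$. Since $\A B=B-1$, equation (\ref{psit}) and its divergence can be written
$$D_t\psi+\delta u=V+Z,\qquad D_t\dv\psi+\delta G=Z',$$
where
\begin{align*}
Z&=B(\delta u+F-\n\Pi')+[u_1^j,\p_jB]m,\\
Z'&=\dv B(\delta u+F)-\nu^{-1}(1-\nu\D)^{-1}\delta P+[u_1^j,\p_j\dv B]m .
\end{align*}
The preceding bounds, the embedding $W^{1,7/2}\hookrightarrow L^\infty$ and lemma \ref{comm} of the appendix give $\|Z\|_{L^2\cap L^\infty}+\|Z'\|_{L^2\cap L^{9/2}}\lesssim h$. As $\dot\xi=\delta u(X_1)+u_2(X_1)-u_2(X_2)$, we get (\ref{zeta}) from (\ref{chain}). By (\ref{max}) and the last bound of lemma \ref{press}, it implies
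$$\|\dot\zeta\|_{40}\lesssim h+\|\Gamma\xi\|_{40}.$$

In the same way, $\dot\ell=-\dv u_1(X_1)+\dv u_2(X_2)$ leads to
$$\dot\eta=-\nu^{-1}\big(P_1(X_1)-P_2(X_2)\big)-\big(G_2(X_1)-G_2(X_2)\big)-Z'(X_1).$$
We can write $P_1(X_1)-P_2(X_2)=\chi\ell=\chi\eta+\chi\dv\psi(X_1)$, where $0\le\chi\le\gamma\max_iP_i(X_i)$. The term $\chi\eta$ has a good sign. The term $\chi\dv\psi(X_1)$ is $O(d)$ in $L^4$, because $\|\chi\|_{36}\lesssim1$ by (\ref{small}). For $2\le s<6$ we have $\|\n G_2\|_s\lesssim\|\rho_2\dot u_2\|_s\lesssim\kappa$. Hence (\ref{max}) gives $\|G_2(X_1)-G_2(X_2)\|_4\lesssim\kappa\|\xi\|_{40}$. Altogether,
\begin{equation}\label{y}
y'\lesssim h+\|\Gamma\xi\|_{40}\lesssim Ah+\epsilon_A\|\xi\|_\infty .
\end{equation}

As $\p_tm\in L^2(\theta,1;H^{-1})$, we may test (\ref{m}) against $\psi$:
$$\frac12E'+d^2=\int\delta u\cdot\psi+\int m\cdot(u_1\cdot\n\psi)-\int m\cdot B\n\delta P+\int F\cdot\psi .$$
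The right-hand side is at most
$$Cd\big(\sqrt E+\|\sqrt{\rho_1}\n\psi\|_2+\|\xi\|_{40}+\|\ell\|_4\big)+Ch\sqrt E .$$
By (\ref{interp}) and Young's inequality, $E'+d^2\le C(1+\kappa^2)(E+y^2)$. Adding (\ref{y}) multiplied by $2y/A$ gives (\ref{J}).\fin

\subsubsection*{Second step: the difference is flat at $t=0$}
We call a function of $\tau$ \emph{flat} if it is $O(\exp(-K|\log\tau|^2))$ as $\tau\to0$, for every $K$. In the frame $\tau$ we set
$$\mathcal D_\tau(t)=\|\xi\|_{40}+\|\ell\|_4+\|m\|_*,\qquad D(\tau)=\|\mathcal D_\tau+d\|_{L^2(\frac12,1)} .$$
Let $\sigma\le1$. When we pass from the frame $\sigma\tau$ to the frame $\tau$, the norms of $\xi$ and $\ell$ are multiplied by $\sigma^{\frac12+\frac N{80}}$ and $\sigma^{\frac N8}$. The $L^s$ norms of $f$ and $g$ in the definition of $\|m\|_*$ are multiplied by $\sigma^{\frac N{2s}}$ and $\sigma^{\frac N{2s}-\frac12}$. All these factors are at most $\sigma^{1/40}$, so
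\begin{equation}\label{gain}
\mathcal D_\tau(\sigma t)\le\sigma^{1/40}\,\mathcal D_{\sigma\tau}(t).
\end{equation}

\begin{lemma}\label{flat}
The function $D$ is flat. So is $\tau\mapsto\|\xi(\tau)\|_\infty$, in the original variables.
\end{lemma}
\pf \emph{$D$ is bounded.} In every frame, $\|\delta u\|_{L^2\cap L^\infty}\lesssim1$ on $[\frac12,1]$. This is immediate, except for the $L^2$ norm when $N=3$. In that case, in the original variables, $\|\p_tu_i\|_2\lesssim k_i(t)t^{-3/4}$. So $u_i$ has a limit in $L^2$ at $t=0$, which must be $u_0$, and $\|u_i(t)-u_0\|_2\lesssim t^{1/4}$, as required.

It follows that $d\lesssim1$ and, by (\ref{max}), that $\|\dot\xi\|_{40}+\|\dot\ell\|_4\lesssim1+\kappa$ on $[\frac12,1]$. We write $\xi$ and $\ell$, which vanish at $t=0$, as sums of their increments on dyadic time intervals. The $j$-th increment is bounded in the frame $2^{-j}\tau$, hence is $O(2^{-j/40})$ in the frame $\tau$. Thus $\|\xi\|_{40}+\|\ell\|_4\lesssim1$. Now (\ref{m}) and (\ref{F}) give $\|\p_tm\|_*\lesssim1+\kappa$ on $[\frac12,1]$. Since $m=\delta(\rho u)-\delta\rho\,u_2$ tends to $0$ in the sense of distributions as $t\to0$, the same summation bounds $\|m\|_*$.

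\emph{$\epsilon_1$ is flat for each $\theta$.} Fix $K$ and let $q=K|\log\tau|$. On $[\theta,1]$ we have $\|\rho_i\|_\infty\le C_\theta\tau^{-1}$ by (\ref{Linf}). So (\ref{MT}) yields
\begin{equation}\label{vq}
\|\n v_2\|_q\lesssim q\|P_2\|_q\le\tau^{1-o(1)},\qquad\|\Gamma\|_q\le\tau^{\frac{39}{40}-o(1)} .
\end{equation}
Therefore $\epsilon_1^{40}\le\sup_{[\theta,1]}\|\Gamma\|_q^q\le\exp(-\frac K2|\log\tau|^2)$ for small $\tau$.

\emph{$D$ is flat.} Let $\theta\le\frac14$, let $\tau$ be small, and let $t_*\in[\theta,2\theta]$. We integrate (\ref{J}) on $[t_*,1]$ with $A=1$, noting that $J\lesssim\mathcal D_\tau^2$. Since $m=\psi-\A\psi$, we also have
$$\|m(t)\|_*\lesssim d(t)+\|m(t_*)\|_*+\int_{t_*}^1h .$$
It follows that $D(\tau)\le C(\mathcal D_\tau(t_*)+\epsilon_1)$, with $C$ independent of $\theta$. Averaging in $t_*$ and using (\ref{gain}), we obtain
$$D(\tau)\le C\theta^{1/40}D(2\theta\tau)+C\epsilon_1 .$$
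We fix $\theta$ with $C\theta^{1/40}\le\frac12$ and iterate. As $D$ is bounded and $\epsilon_1$ is flat, $D$ is flat.

\emph{$\|\xi\|_\infty$ is flat.} By the Gagliardo-Nirenberg inequality between $L^1$ and $W^{1,4}$, the quantity $\int_{1/2}^1\|\delta u\|_\infty\,dt$ is flat. By Morrey's inequality and (\ref{vq}), for small $\tau$,
$$|v_2(X_1)-v_2(X_2)|\le\tau^{3/4}|\xi|^{1-N/q}\le\tau^{1/4}\big(|\xi|+\tau^{\frac q{2N}}\big).$$
Hence $|\dot\xi|\le\kappa|\xi|+\|\delta u\|_\infty+\tau^{q/2N}$ on $[\frac12,1]$. As $K$ is arbitrary, we get in the original variables, for small $\tau$,
$$\|\xi(\tau)\|_\infty\le\tfrac54\|\xi(\tau/2)\|_\infty+\mbox{a flat function}.$$
We iterate, using $\|\xi(t)\|_\infty\lesssim\sqrt t$ and $\frac54<\sqrt2$.\fin

\subsubsection*{Third step: propagation of the smallness}
In the original variables, let $\mathcal N(t)=\|\xi\|_\infty+\|\ell\|_4+d$.

\begin{lemma}\label{step}
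There are constants $c_0\in(0,1)$, $C_1$ and $\Lambda_0$ with the following property. Let $0<t_0<\tau\le\min(T,(1+c_0)t_0)$ and $\Lambda\ge\Lambda_0+|\log t_0|$. Then
$$\mathcal N(t_0)\le e^{-(\Lambda+C_1)^2}\quad\Longrightarrow\quad\int_{t_0}^\tau\mathcal N\,dt\le\frac{c_0t_0}2\,e^{-(\Lambda-C_1)^2}.$$
\end{lemma}
\pf We work in the frame $\tau$, with $\theta=\frac12$, on $[t_*,1]$ where $t_*=t_0/\tau$. By (\ref{Linf}), $P_1$ and $P_2$ are bounded there. By (\ref{kap}), the number
$$\delta_0=\int_{t_*}^1(1+\kappa^2)\,dt$$
tends to $0$ with $c_0$, uniformly in $\tau$. We set
$$r=e^{-\Lambda^2},\qquad L=K\Lambda,\qquad A=K'\Lambda .$$
The constants are chosen in the order $c_0,K,K',C_1,\Lambda_0$, and the constants $C,c_1,c_2$ below do not depend on them. In particular we may assume that $L\le\Lambda^2$. Any fixed power of $\tau$ is at most $e^{C\Lambda}$, so the hypothesis and (\ref{psi}) give
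\begin{equation}\label{init}
\sqrt{J(t_*)}+\|\zeta(t_*)\|_\infty\le e^{(C-2C_1)\Lambda}\,r .
\end{equation}
By (\ref{zeta}), $\|\zeta\|_\infty$ is continuous in time. Let $t^*\le1$ be the largest time such that $\|\zeta\|_\infty\le r$ on $[t_*,t^*]$. We shall prove that $\|\zeta(t^*)\|_\infty\le r/2$, which forces $t^*=1$. All the estimates below are on $[t_*,t^*]$.

\medskip\noindent\emph{(a) Bound for $h$.} Since the pressures are bounded, $\|\Gamma\|_q\le Cq\,e^{C\Lambda/q}$ for all $q\ge40$. Thus $\epsilon_A^{40}\le A^{40}e^{C\Lambda}(Cq/A)^q$. Taking $q=A/(eC)$, we find $c_1>0$ such that $\epsilon_A\le e^{-c_1A}$ when $K'$ is large. We also have $\|\xi\|_\infty\le r+Cd$. So (\ref{J}) gives
$$J'+\tfrac14d^2\le CA(1+\kappa^2)J+2e^{-2c_1A}r^2 .$$
We require that $C\delta_0\le c_1/2$, and we take $C_1$ so large that the right-hand side of (\ref{init}) is at most $e^{-c_1A}r$. Gr\"onwall's lemma and $y^2\le AJ$ then yield
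\begin{equation}\label{Sigma}
\Sigma:=\|\zeta(t_*)\|_\infty+\int_{t_*}^{t^*}h\,dt\le e^{-c_1A/2}\,r .
\end{equation}

\noindent\emph{(b) Pointwise bound for $\dot\zeta$.} We now write $u,v,P$ for $u_2,v_2,P_2$. The kernel $\mathcal V$ of $-B\n$ on $\T_R$ satisfies $|\mathcal V(z)|+|z||\n\mathcal V(z)|\lesssim|z|^{1-N}$. Hence
$$|\mathcal V(z_1)-\mathcal V(z_2)|\lesssim\sum_i|z_i|^{1-N}\min(1,s/|z_i|)\qquad\mbox{if }|z_1-z_2|\le s .$$
The image of $p\,\pi$ under $X_i$ has density at most $P_i\le C$. By (\ref{Pi}) we obtain, for every $s\ge r^2$,
\begin{equation}\label{V}
|V(x)-V(x')|\lesssim\Lambda^2s\ \mbox{ if }|x-x'|\le s,\qquad\|V\|_\infty\lesssim\Lambda^2s\ \mbox{ if }\|\xi\|_\infty\le s .
\end{equation}

Call a time \emph{good} if $\|\psi\|_\infty\le r$. At the other times, $r+\|\xi\|_\infty\lesssim\|\psi\|_\infty\lesssim d$. Then (\ref{zeta}), (\ref{zyg}), (\ref{V}) and the bound $\|\n v_{[r]}\|_\infty\lesssim\Lambda^2$ give
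\begin{equation}\label{bad}
\|\dot\zeta\|_\infty\lesssim\Lambda^2h .
\end{equation}
At a good time $|\xi|\le2r$. Comparing $v$ with $v_{[re^{-L}]}$ and using (\ref{zyg}), we get
$$|v(X_1)-v(X_2)|\le\big(|\n v_{[r]}(X_2)|+CL\big)|\xi|+Cre^{-L}.$$
Since $|\xi|\le|\zeta|+Cd$, it follows that
\begin{equation}\label{good}
|\dot\zeta|\le\big(|\n v_{[r]}(X_2)|+CL+\kappa\big)|\zeta|+|V(X_1)|+C\Lambda^2h+Cre^{-L}.
\end{equation}
Proposition \ref{strain} controls the first term along each trajectory. But $V$ couples all the trajectories, and (\ref{V}) loses a factor $\Lambda^2$ where we can only afford $\Lambda$. We deal with this by means of a weight.

\medskip\noindent\emph{(c) The weight.} Fix $\omega_0\in\Omega$ outside a null set, and let $x_0(t)=X_2(t,\omega_0)$. Since $\p_tP+\dv(Pu)=(1-\gamma)P\dv u=O(1+\kappa)$, proposition \ref{strain} applies and defines $S$ and $H$. We set
$$\varrho(t,x)=\max(r,|x-x_0(t)|),\qquad W(t,x)=\varrho^{-N+\frac1\Lambda}\exp\Big(-\frac{H(t,\varrho)}\Lambda\Big).$$
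As $\log(eR/r)\lesssim\Lambda^2$, we have
\begin{equation}\label{W}
e^{-C\Lambda}\varrho^{-N}\le W\le C\varrho^{-N},\qquad\int W\,dx\lesssim\Lambda^2,
\end{equation}
and $W$ varies by a bounded factor over distances $O(r)$. Along any trajectory $X_2(t,\omega)$, inequality (\ref{taylor}) gives $|\frac d{dt}\log\varrho|\le|S(t,\varrho)|+C(1+\kappa)$. So, by (\ref{key}),
\begin{equation}\label{dW}
\frac d{dt}\log W(t,X_2)+2|S(t,\varrho)|\le C|S(t,\varrho)|-\frac\nu{2\Lambda}|S(t,\varrho)|^2+C\Lambda(1+\kappa)\le C\Lambda(1+\kappa).
\end{equation}

Let $\rho_*$ be the supremum of $\rho_1$ and $\rho_2$ on $[t_*,1]\times\T_R$, and let $\pi_*=\pi/\rho_*$. The images of $\pi_*$ under $X_1$ and $X_2$ have density at most $1$, and $p\,\pi\le C\pi_*$. We define
$$Y^2=\int_\Omega|\zeta|^2\,W(t,X_2)\,d\pi_* .$$
At a good time, (\ref{Pi}) and (\ref{max}) give, for every smooth vector field $\varphi$,
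$$\Big|\int V\cdot\varphi\Big|\lesssim\sum_i\int_\Omega|\xi|\,\big(\M_{4r}\n\dv B\varphi\big)(X_i)\,d\pi_*\lesssim(Y+\Lambda h)\,\|\M_{4r}\n\dv B\varphi\|_{L^2(W^{-1})}.$$
The operator $\M_{4r}$ has norm $O(1)$ on $L^2(W^{-1})$, because $W$ is essentially constant at scale $r$. By lemma \ref{weight} of the appendix and duality, $\n\dv B$ has norm $O(\Lambda)$ on this space. Therefore, at good times,
\begin{equation}\label{VW}
\|V\|_{L^2(W)}\lesssim\Lambda\,(Y+\Lambda h).
\end{equation}

Next let $g(x)=\big(|\n v_{[r]}(x)-S(t,\varrho(t,x))|-L\big)_+$. The function $\n v_{[r]}$ is bounded in $BMO$. For $s\ge r$, its mean on the ball $B(x_0,s)$ is $\n v_{[s]}(x_0)+O(1)$; this follows from (\ref{zyg}) and from the divergence theorem applied to $v_{[r]}-v_{[s]}$. By the John-Nirenberg inequality there is $c_2\in(0,1)$ such that $\int_{\{s/2\le\varrho\le s\}}g^2\lesssim s^Ne^{-2c_2L}$. Summing over the $O(\Lambda^2)$ dyadic values of $s$, we get
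\begin{equation}\label{g}
\|g\|_{L^2(W)}\lesssim\Lambda e^{-c_2L}.
\end{equation}

We now differentiate $Y^2$. In (\ref{good}) we use $|\n v_{[r]}(X_2)||\zeta|\le(|S(t,\varrho)|+L)|\zeta|+rg(X_2)$. The term containing $S$ is absorbed by (\ref{dW}). With (\ref{bad}), (\ref{W}), (\ref{VW}) and (\ref{g}), we obtain at almost every time, good or not,
$$Y'\le CL(1+\kappa)Y+C\Lambda^3\big(h+re^{-c_2L}\big).$$
Consequently
\begin{equation}\label{Y}
Y\le C\Lambda^3e^{C\delta_0L}\big(\Sigma+re^{-c_2L}\big).
\end{equation}

\noindent\emph{(d) Return to the particle $\omega_0$.} Let $s=re^{-c_2L/3}$. At a good time we compare $V(X_1(\omega_0))$ with the mean of $V$ on the ball $B(X_1(\omega_0),s)\subset B(x_0,3r)$. By (\ref{V}) and (\ref{W}), and since $N\le3$,
$$|V(X_1(\omega_0))|\le e^{C\Lambda+c_2L/2}\,\|V\|_{L^2(W)}+C\Lambda^2re^{-c_2L/3}.$$
Moreover $\n v_{[r]}(x_0)=S(t,r)$, and (\ref{key}) gives $\int_{t_*}^1|S(t,r)|^2dt\lesssim\Lambda^2$. We integrate (\ref{bad}) and (\ref{good}) at $\omega_0$, using (\ref{VW}) and (\ref{Y}):
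$$|\zeta(t^*,\omega_0)|\le e^{C\Lambda+C\delta_0L}\big(e^L\Sigma+re^{-c_2L/3}\big).$$
The constants do not depend on $\omega_0$. We choose $c_0$ so that also $C\delta_0\le c_2/12$, then $K\ge12C/c_2$, and then $K'\ge6K/c_1$. By (\ref{Sigma}),
$$\|\zeta(t^*)\|_\infty\le e^{2L}\Sigma+re^{-c_2L/6}\le r\big(e^{-L}+e^{-c_2L/6}\big)\le r/2 .$$

Hence $t^*=1$. In the frame $\tau$ we have $\|\xi\|_\infty+\|\ell\|_4+d\le r+Ch$. Going back to the original variables and using (\ref{Sigma}), we find $\int_{t_0}^\tau\mathcal N\,dt\le e^{C\Lambda-\Lambda^2}$. This gives the lemma when $C_1$ and $\Lambda_0$ are large.\fin

\subsubsection*{Conclusion}
Let $K_1$ be a large constant. By lemma \ref{flat}, there are arbitrarily small times $t_0$ such that
$$\mathcal N(t_0)\le\exp\big(-(K_1|\log t_0|)^2\big).$$
Set $\Lambda_j'=K_1|\log t_0|-2jC_1$, and suppose that $\mathcal N(t_j)\le\exp(-(\Lambda_j')^2)$. We apply lemma \ref{step} at $t_j$, with $\Lambda=\Lambda_j'-C_1$ and $\tau=\min(T,(1+c_0)t_j)$. If $\tau<T$, it provides a time
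$$t_{j+1}\in\big[(1+\tfrac{c_0}2)t_j,\,(1+c_0)t_j\big]\quad\mbox{with}\quad\mathcal N(t_{j+1})\le\exp(-(\Lambda_{j+1}')^2).$$
We reach $T$ in at most $C_2|\log t_0|$ steps, where $C_2$ does not depend on $K_1$. Take $K_1=2C_1C_2+3$. For small $t_0$, the condition on $\Lambda$ in lemma \ref{step} then holds at every step, and summing the conclusions gives
$$\int_{t_0}^T\mathcal N\,dt\le C\exp(-|\log t_0|^2).$$
Letting $t_0\to0$, we get $\mathcal N=0$ almost everywhere. Thus $u_1=u_2$ and $X_1=X_2$, and $\rho_1=\rho_2$ by (\ref{push}). Theorem \ref{th1} is proved.\fin

\section{Continuation, and growth of the density}\label{s6}
\subsection*{Proof of theorem \ref{th2}}
We consider the smooth approximate solutions of section \ref{s5}. By (\ref{Phi}), for small $\e_0$ the constant $M$ and the existence time $T_0\le1$ can be chosen to depend only on $M_0$. By (\ref{Linf}), there is $M_1\ge2M$, depending only on $M_0$, such that $\rho\le M_1$ on $[T_0/4,T_0]$.

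Suppose that $\rho\le2M_1$ on $[T_0/4,T]$. The energy inequality, written relative to the constant state $\av{\rho_0}$, gives
$$\sup_{[T_0/4,T]}\big(\|\rho-\av{\rho_0}\|_2^2+\|\sqrt\rho\,u\|_2^2\big)+\int_0^T\|\n u\|_2^2\,dt\lesssim\e_0^2 .$$
In particular $\|P-\av P\|_4\lesssim\sqrt{\e_0}$. Inequality (\ref{coer}) now follows from Poincar\'e's inequality and the conservation of mass. We may therefore apply proposition \ref{hoff} in the frame $T_0$, with $2M_1$ in place of $M$, on each translate of $[\frac14,1]$. This gives
$$\int_s^t\|\n w\|_\infty\lesssim\sqrt{\e_0}\,(1+t-s)\qquad(T_0\le s\le t\le T).$$
Along a trajectory, $\frac d{dt}\log\rho\le\|\dv w\|_\infty-aM^\gamma/\nu$ whenever $\rho\ge M_1$. For small $\e_0$ it follows that $\rho\le M_1e^{C\sqrt{\e_0}}<2M_1$.

These bounds thus hold throughout the lifespan. The continuation and compactness arguments of section \ref{s5} show that the approximate solutions are global, and that they converge to a solution which lies in every $\E_T$.\fin

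\subsection*{Proof of theorem \ref{th3}}
The $j$-th dyadic block of $\phi$ has norm $O(j^{-3/5})$ in $H^{N/2}$, so $\phi\in H^{N/2}$. Suppose that $\rho$ is bounded on $(0,t_1)\times\T$, with $t_1\le\min(1,T)$. We use the identity of \cite{De,Li}: with $\Theta=\D^{-1}\dv(\rho u)$,
$$(\p_t+u\cdot\n)(\nu\log\rho+\Theta)=\av P-P+\mathcal R,\qquad\mathcal R=[u^i,\p_i\p_j\D^{-1}](\rho u^j).$$
Let $\tilde k(\tau)=k(\tau)+\tau^{1/4}$. In the frame $\tau\le t_1$, at time $1$, we have $\|\n u\|_{L^2\cap L^4}\lesssim\tilde k$ and $|\av u|\lesssim\sqrt\tau$. If $N=2$ we also have $\|u\|_2\lesssim1$. The Sobolev and Gagliardo-Nirenberg inequalities give $\|u\|_{L^6\cap C^{1/4}}\lesssim\tilde k^{2/3}+\tilde k$. Moreover
$$\|\mathcal R\|_3\lesssim\|u\|_6^2,\qquad|\mathcal R(x)|\lesssim\int\frac{|u(x)-u(y)|}{|x-y|^N}|u(y)|\,dy\lesssim\|u\|^2_{L^6\cap C^{1/4}} .$$
In the original variables, H\"older's inequality then gives, uniformly in $q\ge3$,
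$$\int_0^{t_1}\|\mathcal R\|_q\,dt\lesssim\int_0^{t_1}\big(\tilde k^{4/3}+\tilde k^2\big)t^{\frac N{2q}}\frac{dt}t\lesssim q^{1/3}.$$
We have $\Theta(0)=\phi-\av\phi$, and $\Theta(t_1)$ is bounded. So (\ref{chain}) yields $\phi(X(0))\le C+\int_0^{t_1}|\mathcal R(t,X(t))|\,dt$. Taking $L^q(\pi)$ norms, we get $\|\phi_+\|_q\lesssim q^{1/3}$. But integration over $\{|x|\le e^{-q}\}$ shows that $\|\phi_+\|_q\ge cq^{2/5}$ for large $q$, a contradiction.\fin

\section{Appendix}
We prove here the two harmonic analysis lemmas used in section \ref{s5}. The constants are uniform for $R$ bounded from below.

\begin{lemma}\label{comm}
On $\T_R$ we have
$$\|[u^j,\p_jB]m\|_{L^2\cap L^\infty}+\|[u^j,\p_j\dv B]m\|_{L^2\cap L^{9/2}}\lesssim\|\n u\|_{50}\,\|m\|_{L^2+L^{40/21}} .$$
\end{lemma}
\pf The two multipliers have smooth symbols of order $-n$, with $n=1$ and $n=0$ respectively. Away from the origin their kernels on $\R^N$ are $O(|z|^{n-N}(1+|z|)^{-4})$, see \cite{St}. By Morrey's inequality, the commutators are bounded pointwise by $C\|\n u\|_{50}\,Q_n*|m|$, where
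$$Q_n(z)=|z|^{n+1-N-\frac N{50}}(1+|z|)^{-4}.$$
The periodization of $Q_1$ is bounded in $L^s$ for $1\le s\le\frac52$, and that of $Q_0$ for $1\le s\le\frac{29}{20}$. Young's inequality gives the result, because $\frac{21}{40}+\frac25<1$ and $\frac{21}{40}+\frac{20}{29}<1+\frac29$.\fin

The second lemma is a quantitative form of Stein's theorem on power weights \cite{St57}.

\begin{lemma}\label{weight}
Let $\mathcal T$ be bounded on $L^2(\T_R)$, with a kernel which is $O(|x-y|^{-N})$ off the diagonal. Let $\varrho=\max(r,|x-x_0|)$ and $W=\varrho^{-N}e^{\beta(\log\varrho)}$, where $\Lambda^{-1}\le\beta'\le1$. Then
$$\|\mathcal Tf\|_{L^2(W)}\le C\Lambda\|f\|_{L^2(W)}.$$
\end{lemma}
For the weight of lemma \ref{step} we have $\beta'=(1+P_{[\varrho]}(x_0))/\Lambda$, so the hypothesis holds when $\Lambda$ is large.

\medskip\pf Let $r_j=2^jr$ and $\mathcal C_j=\{r_j\le\varrho<2r_j\}$ for $j\ge0$. We have
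$$\|\mathcal T(f\mathbf 1_{\mathcal C_j})\|_{L^2(\mathcal C_i)}\lesssim2^{-N|i-j|/2}\|f\|_{L^2(\mathcal C_j)} .$$
This follows from the $L^2$ bound if $|i-j|\le1$, and from the kernel bound otherwise. On $\mathcal C_j$ the weight is comparable to $r_j^{-N}e^{\beta(\log r_j)}$. Setting $a_j=\|f\mathbf 1_{\mathcal C_j}\|_{L^2(W)}$, we deduce that
$$\|\mathbf 1_{\mathcal C_i}\mathcal Tf\|_{L^2(W)}\lesssim\sum_{j\le i}2^{-(N-\frac12)(i-j)}a_j+\sum_{j>i}2^{-\frac{j-i}{2\Lambda}}a_j .$$
Young's inequality on $\ell^2(\mathbb Z)$ completes the proof.\fin

\end{document}
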